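\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\E}{E}
\newcommand{\eps}{\epsilon}
\newcommand{\Sieve}{\mbox{\tt Sieve}}
\newcommand{\Test}{\mbox{\tt Test}}
\newcommand{\Degree}{\mbox{\tt Degree}}
\newcommand{\Move}{\mbox{\tt Move}}

\title{Round Compression for Maximal Independent Set\\in Optimal EREW Time and Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exclusive-read exclusive-write (EREW) PRAM is the weakest standard model of shared-memory parallel computation. We study how fast it can find a maximal independent set in a graph with $n$ vertices and $m$ edges. The classic randomized algorithms from 1986 take $O(\log^2 n)$ time, because they run for $O(\log n)$ rounds and spend $O(\log n)$ steps on each. We give a randomized algorithm that takes $O(\log n)$ time and $O(m+n)$ work, and succeeds with high probability on every graph. The time bound is optimal.

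The algorithm builds on round compression, a technique from massively parallel computation in which a batch of $k$ rounds is confined to a subgraph of degree about $2^{O(k)}$. We prepare such subgraphs for all batch lengths concurrently, so that a round costs only a constant number of steps. The same construction finds a maximal independent set in $O(\log n)$ space, given read-only access to $O(\log^2 n)$ random bits. In particular, the problem has branching programs of polynomial size.
\end{abstract}

\section{Introduction}

The \emph{parallel random access machine} (PRAM) is the classic model for shared-memory algorithms. In its weakest standard variant, the \emph{EREW PRAM}, no two processors may access the same memory cell in the same step. An algorithm that uses concurrent reads and writes can be simulated in this variant with a logarithmic slowdown~\cite{JaJ92}. A long-standing theme in parallel algorithms is to determine for which problems the slowdown can be avoided.

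The \emph{maximal independent set} (MIS) problem is a central test case. Karp and Wigderson~\cite{KW85} placed it in NC, and Luby~\cite{Lub86} and Alon, Babai, and Itai~\cite{ABI86} gave randomized algorithms that run for $O(\log n)$ rounds. In every round, each vertex collects information from all its neighbors. Without concurrent writes this takes a logarithmic number of steps, so the total time is $O(\log^2 n)$. The parallel greedy algorithm~\cite{BFS12,FN18} has the same number of rounds and the same cost per round. We know of no published algorithm for general graphs that takes $o(\log^2 n)$ time, even with concurrent reads and polynomially many processors.

The same product appears in the space complexity of the problem. Luby's algorithm can be evaluated recursively with $O(\log n)$ bits per round, which gives $O(\log^2 n)$ bits in total~\cite{BRS21}. In this paper, we remove the second logarithmic factor from both bounds. We keep the number of rounds at $O(\log n)$ and make the cost of a round constant.

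\paragraph{Recent developments.} Recent work on parallel MIS has concentrated on the work of deterministic algorithms with polylogarithmic depth~\cite{GG25,GJ26}. Khoury and Schild~\cite{KS26} proved that distributed algorithms need $\Omega(\log n/\log\log n)$ rounds, so little can be gained by reducing the number of rounds of a local algorithm. A recent preprint~\cite{Ope26} announces that $\mathsf{L}=\mathsf{BPL}$. We do not use this result. It also does not derandomize our space bound, since our algorithm reads its random bits many times.

\subsection{The EREW PRAM}

A PRAM consists of synchronous processors that share a memory of $O(\log n)$-bit words. In one step, a processor can read or write a word, perform an arithmetic operation, or draw a random word. The \emph{CREW PRAM} is the stronger variant that permits concurrent reads. The \emph{work} of an algorithm is its time multiplied by its number of processors.

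The input graph $G=(V,E)$ is given in the usual form. Every edge appears as two \emph{darts}, one for each endpoint, and the two darts point to each other. The darts are stored in an array in which those of each vertex form a contiguous \emph{segment}.

Logarithms are binary, and we assume that $n$ is large enough. An event holds \emph{with high probability} if it fails with probability at most $n^{-c}$, where the constant $c$ can be chosen freely and affects only hidden constants.

\subsection{Maximal Independent Set in Logarithmic Time}

A set of vertices is \emph{independent} if it contains no two neighbors. It is a \emph{maximal} independent set if, in addition, every vertex outside it has a neighbor in it. Our main result determines the time needed to find such a set without concurrent writes.

\begin{theorem}\label{thm:time}
A randomized EREW PRAM can find a maximal independent set with high probability in $O(\log n)$ time and $O(m+n)$ work. Every CREW PRAM algorithm that fails with probability at most $n^{-3}$ needs $\Omega(\log n)$ time, for any number of processors.
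\end{theorem}

The upper bound is Theorem~\ref{thm:upper}. The lower bound, Theorem~\ref{thm:lower}, is a short reduction to a result of Cook, Dwork, and Reischuk~\cite{CDR86}. Section~\ref{sec:ext} gives consequences for maximal matching and coloring.

\subsection{Maximal Independent Set in Logarithmic Space}

In the space-bounded model, the input is read-only, the output is write-only, and only the working memory is counted. Besides the $O(\log^2 n)$ bound above, Biswas, Raman, and Saurabh~\cite{BRS21} give an $O(\Delta\log n)$-space algorithm for graphs of maximum degree $\Delta$. We obtain logarithmic space for all graphs.

\begin{theorem}\label{thm:space}
Given read-only access to $O(\log^2 n)$ random bits, one can find a maximal independent set with high probability in $O(\log n)$ space. Moreover, one can find a maximal independent set deterministically in $O(\log n)$ space, given a polynomial-length advice string that depends only on $n$.
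\end{theorem}

Thus the problem lies in $\mathsf{FL}/\mathrm{poly}$, that is, it has branching programs of polynomial size. We do not obtain a uniform deterministic logspace algorithm unconditionally. In Section~\ref{sec:space}, we derive one from a standard hardness assumption.

\subsection{Our Techniques}

Our starting point is round compression in the form given by Onak~\cite{Ona18} and, independently, by Ghaffari and Uitto~\cite{GU19}. A batch of $k$ rounds of a peeling algorithm involves only a sampled subgraph of degree about $2^{O(k)}$, and this subgraph can be extracted before the batch begins. In those works, the low degree lets a machine collect a large neighborhood. We use it differently: on such a subgraph, a round costs $O(k)$ parallel steps, or $O(k)$ bits of a recursion stack. A single batch length suggests a bound of roughly $\log^{3/2}n$. Nesting the batches, as in the local computation algorithm of~\cite{GU19}, would still leave extra factors of $\log\log n$. Three further ideas lead to the optimal bound.

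First, we process all batch lengths concurrently. The subgraph for a future round is refined in stages. The stage of scale $\ell$ takes $O(\ell)$ steps and uses information that is about $\ell$ rounds old, so it can run while the intervening rounds are played. This schedule is inspired by the concurrent threads of Chong, Han, and Lam~\cite{CHL01}. The closest precedent for the refinement is the local computation algorithm of Ghaffari~\cite{Gha22}, which also maintains shrinking sets of neighbors for future rounds and caps their size exponentially in the lookahead. His goal is to bound how many vertices each vertex consults. We must also bound how many vertices consult it.

Second, our sampling ignores degrees, which are too expensive to compute. Like Afek et al.~\cite{AAB11}, we try all rates $2^{-i}$, but we try all of them in every round. Degree bounds are enforced by discarding sampled vertices. When two samples interfere, it is always the later one that gives way, even if the excessive degree belongs to a vertex of the earlier one. Consequently, the outcome of a round does not depend on the randomness of later rounds.

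Third, we charge the discarded vertices to the sum of the fourth powers of the degrees at an earlier time. A first-moment calculation shows that the charge at scale $\ell$ is exponentially small in $\ell$. This yields a linear recurrence whose solution decays geometrically.

\subsection{Comparison to Connectivity}

Connectivity once had the same $O(\log^2 n)$ bounds as MIS. Its EREW time was reduced to $O(\log^{3/2}n)$~\cite{JM95}, then to $O(\log n\log\log n)$~\cite{CL95}, and finally to $O(\log n)$~\cite{HZ96,CHL01}, with linear work in the randomized algorithm of Halperin and Zwick~\cite{HZ96}. Its space was reduced to $O(\log n)$ by Reingold~\cite{Rei08}, whose method of walking in an implicit graph we borrow. Our results bring MIS to the same time and space bounds. The remaining difference is that connectivity is known to attain both of them deterministically.

\section{Round Compression at All Scales}\label{sec:process}

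In this section, we define a random process that produces an independent set, and we analyze it without reference to a machine model. Sections~\ref{sec:erew} and~\ref{sec:space} evaluate the process.

Let $L=\lceil\log n\rceil$. The process has three parameters: a small constant $\eps$, which is a power of $1/2$, a number of rounds $T=\Theta(\log n)$, and an integer $h\in[0,L]$. Its goal is to leave a graph of maximum degree less than $2^h$. The choice $h=0$ gives a maximal independent set.

A \emph{type} is a pair $\alpha=(i,t)$, where $h\le i\le L$ is its \emph{level} and $1\le t\le T$ is its \emph{round}. For each type, the \emph{sample} $S_\alpha$ contains every vertex independently with probability $\eps2^{-i}$. We always write $\alpha=(i,t)$ and $\beta=(j,s)$.

We say that $\beta$ \emph{precedes} $\alpha$ if $s<t$, or if $s=t$ and $j\ge i$. Every type precedes itself, and of any two types, one precedes the other. If $\beta$ precedes $\alpha$, we define
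\[
\dist(\alpha,\beta)=\max\{t-s,\ |i-j|\},
\]
and we say that $\beta$ \emph{outranks} $\alpha$ if $j-i\ge\dist(\alpha,\beta)/2$. A preceding type from the same round always outranks $\alpha$.

A \emph{scale} is a power of two. Let $\Lambda$ be the least scale greater than $\max\{L,T\}$. For a scale $\ell$, let $P(\alpha,\ell)$ be the set of types that precede $\alpha$ at distance less than $\ell$. Then $|P(\alpha,\ell)|\le2\ell^2$, and $P(\alpha,\Lambda)$ contains all types that precede $\alpha$. For a given $\alpha$, a type $\beta$ is \emph{due} at the least scale $\ell$ with $\beta\in P(\alpha,\ell)$. At that scale, $\dist(\alpha,\beta)\ge\lfloor\ell/2\rfloor$.

Each sample is thinned to a sequence of sets $R_\alpha^\Lambda\supseteq\dots\supseteq R_\alpha^2\supseteq R_\alpha^1$. We put $R^\ell_\alpha=S_\alpha$ for $\ell>\Lambda$, and we define $R^\ell_\alpha$ for $\ell\le\Lambda$ by Algorithm~\ref{alg:sieve}. The elements of $W_\alpha=R_\alpha^1$ are the \emph{winners} of type $\alpha$.

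\begin{algorithm}[ht]
\caption{$\Sieve(\alpha,\ell)$: one stage of thinning a sample}\label{alg:sieve}
\KwIn{a type $\alpha$ and a scale $\ell\le\Lambda$}
\KwOut{the set $R_\alpha^\ell$}
\BlankLine
$A\leftarrow R_\alpha^{2\ell}$\;
\ForEach{$\beta\in P(\alpha,\ell)$}{
  $B\leftarrow R_\beta^{16\ell}$\;
  Mark every $u\in A$ that satisfies at least one of the following:\;
  \quad(a) $u$ has more than $4^\ell$ neighbors in $B$\;
  \quad(b) $u$ has a neighbor in $B$ that has more than $4^\ell$ neighbors in $A$\;
  \quad(c) $\beta$ is due at $\ell$ and outranks $\alpha$, and $u$ has a neighbor in $B$\;
  \quad(d) $\beta$ is due at $\ell$ and does not outrank $\alpha$, and $u$ has a neighbor in $W_\beta$\;
}
\Return{the unmarked vertices of $A$}
\end{algorithm}

Rules (a) and (b) keep the degrees low. Rules (c) and (d) ensure independence. Rule (d) applies when there is time to wait for the winners of type $\beta$. Otherwise, rule (c) makes $u$ give way to every neighbor that might still win. This is affordable because an outranking type at a large distance has a much smaller sampling rate.

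We need three more definitions. The \emph{clock} of the set $R_\alpha^\ell$ is
\[
\tau(\alpha,\ell)=8(i+t)-\ell .
\]
It lies in $[-\Lambda,16\Lambda]$ whenever $\ell\le\Lambda$. For an integer $t$, let $U_t$ be the set of vertices that have no neighbor among the winners of rounds before $t$. Thus $U_t=V$ for $t\le1$. Finally, for $\ell\le2\Lambda$ and $\beta\in P(\alpha,\ell)$, let $H^\ell_{\alpha,\beta}$ be the bipartite graph whose left side is a copy of $R_\alpha^\ell$, whose right side is a copy of $R_\beta^{16\ell}$, and whose edges are those of $G$ between the two sets.

\begin{lemma}\label{lem:structure}
The following statements hold for every outcome of the samples.
\begin{enumerate}
\item Every set used by $\Sieve(\alpha,\ell)$ has clock at most $\tau(\alpha,\ell)-\ell$. Hence all sets are well defined. The set $U_t$ depends only on the samples of rounds before $t$.
\item No two winners are adjacent, and $R_\alpha^\ell\subseteq U_{t-\ell}$ for every scale $\ell$.
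\item The graph $H^\ell_{\alpha,\beta}$ has maximum degree at most $4^\ell$. For $\ell\le\Lambda$, it is an induced subgraph of $H^{2\ell}_{\alpha,\beta}$, and rules (a)--(d) can be evaluated on $H^{2\ell}_{\alpha,\beta}$, given membership in $R_\beta^{16\ell}$ and, for rule (d), in $W_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tau=\tau(\alpha,\ell)$. The set $A$ has clock $\tau-\ell$. Since $j+s\le i+t+\ell$, the set $B$ has clock at most $8(i+t)-8\ell\le\tau-\ell$.

The set $W_\beta$ is used only if $\beta$ is due at $\ell$ and does not outrank $\alpha$. In this case, the distance $x=\dist(\alpha,\beta)$ is positive, so $x\ge\ell/2$. Also $j-i<x/2$. Either $t-s=x$ or $i-j=x$, and in both cases $(i+t)-(j+s)>x/2\ge\ell/4$. Therefore $\tau(\beta,1)<8(i+t)-2\ell=\tau-\ell$. The last claim of part 1 holds because $\Sieve(\alpha,\ell)$ refers only to types of round at most $t$.

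For part 2, suppose that $u\in R_\alpha^\ell$ and that $\beta$ is due at a scale $\ell'\ge\ell$. Then $u$ was not marked at scale $\ell'$. Since $W_\beta\subseteq R_\beta^{16\ell'}$, rule (c) or (d) shows that $u$ has no neighbor in $W_\beta$. For $\ell=1$, this covers all types that precede $\alpha$, which proves that no two winners are adjacent. For general $\ell$, it covers all types of round less than $t-\ell$, so $u\in U_{t-\ell}$.

For part 3, the degree bound is trivial when $\ell=2\Lambda$. When $\ell\le\Lambda$, rule (a) bounds the degrees on the left. A vertex on the right either has at most $4^\ell$ neighbors in $A$ or loses all of them by rule (b). Finally, the sides of $H^{2\ell}_{\alpha,\beta}$ are $A\supseteq R_\alpha^\ell$ and $R_\beta^{32\ell}\supseteq B\supseteq W_\beta$, so this graph contains every edge that the rules inspect.
\end{proof}

By part 2, all winners belong to $U_{T+1}$, and every vertex outside $U_{T+1}$ is adjacent to a winner. Hence $U_{T+1}$ is a maximal independent set as soon as it induces no edges. The next lemma shows that the process makes enough progress despite the vertices it discards.

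\begin{lemma}\label{lem:progress}
Let $\eps$ be a sufficiently small constant, and let $T$ be a sufficiently large constant multiple of $\log n$. With high probability, $G[U_{T+1}]$ has maximum degree less than $2^h$.
\end{lemma}

\begin{proof}
Let $d_t(v)$ be the degree of $v$ in $G[U_t]$, or zero if $v\notin U_t$. It does not increase with $t$. Call $v$ \emph{heavy at time $t$} if $d_t(v)\ge2^h$, and let
\[
\Phi_t=\sum_{v\text{ heavy at time }t}d_t(v)^4 .
\]

\emph{The gain in a round.} Fix a round $t$. For a vertex $v$ that is heavy at time $t$, let $\alpha_v=(\lceil\log d_t(v)\rceil,t)$, which is a valid type. A \emph{helper} of $v$ is a neighbor of $v$ in $U_t\cap S_{\alpha_v}$. Conditioned on the earlier rounds, the expected number $\mu$ of helpers lies in $[\eps/2,\eps]$. So $v$ has a helper with probability at least $\mu-\mu^2/2\ge\eps/4$.

If a helper belongs to $W_{\alpha_v}$, then $v\notin U_{t+1}$, and the term of $v$ disappears from the potential. A helper cannot be marked by rule (d), because that rule concerns only winners of earlier rounds and the helper is in $U_t$. Let $Z_\ell$ be the sum of $d_t(v)^4$ over all pairs $(v,u)$ such that $u$ is a helper of $v$ and $\Sieve(\alpha_v,\ell)$ marks $u$ by rule (a), (b), or (c). Then
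\begin{equation}\label{eq:gain}
\E[\Phi_{t+1}]\le(1-\eps/4)\E[\Phi_t]+\sum_{\ell\le\Lambda}\E[Z_\ell].
\end{equation}

\emph{The loss at a scale.} Fix $\ell$, and let $\sigma=t-17\ell$. In this part of the proof, neighborhoods $N(\cdot)$, degrees $d(\cdot)$, and heaviness refer to $G[U_\sigma]$. For $\alpha=(i,t)$ and $\beta\in P(\alpha,\ell)$, Lemma~\ref{lem:structure} gives
\[
A\subseteq S_\alpha\cap U_\sigma\qquad\text{and}\qquad B\subseteq S_\beta\cap U_{s-16\ell}\subseteq S_\beta\cap U_\sigma .
\]
Let $\chi=1$ if $\beta$ is due at $\ell$ and outranks $\alpha$, and let $\chi=0$ otherwise. For $u\in U_\sigma$, define
\[
Y(u,\alpha,\beta)=\mathbf 1[u\in S_\alpha]\sum_{w\in N(u)\cap S_\beta}
\Bigl(4^{-\ell}+4^{-\ell}\,\bigl|(N(w)\cap S_\alpha)\setminus\{u\}\bigr|+\chi\Bigr).
\]
If $\beta$ causes $u$ to be marked by rule (a), (b), or (c), then $Y(u,\alpha,\beta)\ge1$, on account of the first, second, or third term, respectively.

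A vertex $v$ that is heavy at time $t$ is also heavy at time $\sigma$. The level $i$ of $\alpha_v$ satisfies $d_t(v)\le2^i<2d(v)$. Summing over all levels with $2^i<2d(v)$, we obtain
\begin{equation}\label{eq:loss}
Z_\ell\le\sum_{v\text{ heavy}}\ \sum_{i:\,2^i<2d(v)}2^{4i}\sum_{u\in N(v)}\ \sum_{\beta\in P((i,t),\ell)}Y(u,(i,t),\beta).
\end{equation}

Condition on the samples of rounds before $\sigma$. They determine $U_\sigma$, and hence the ranges of all four sums in~\eqref{eq:loss}. The samples that appear in $Y$ belong to rounds after $t-\ell$, so they are independent of the conditioning. Each product of indicators in the expansion of $Y$ involves two or three distinct vertices. We have $2^{-j}\le2^{\ell-i}$ for every $\beta$. If $\chi=1$, then $j-i\ge(\ell-1)/4$, so $2^{-j}\le2\cdot2^{-\ell/4}2^{-i}$. Therefore
\[
\E[Y(u,\alpha,\beta)]\le3\eps^2\,2^{-\ell/4}\Bigl(2^{-2i}d(u)+2^{-3i}\sum_{w\in N(u)}d(w)\Bigr).
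\]
Over the levels in~\eqref{eq:loss}, we have $\sum_i2^{2i}\le6d(v)^2$ and $\sum_i2^i\le4d(v)$. There are at most $2\ell^2$ types $\beta$. So the conditional expectation of $Z_\ell$ is at most $6\eps^2\ell^22^{-\ell/4}(6\Sigma_1+4\Sigma_2)$, where
\[
\Sigma_1=\sum_{v\text{ heavy}}\sum_{u\in N(v)}d(v)^2d(u),\qquad
\Sigma_2=\sum_{v\text{ heavy}}\sum_{u\in N(v)}\sum_{w\in N(u)}d(v)d(w).
\]

Charge each term to a vertex $x$ of largest degree on its walk, which is $(v,u)$ or $(v,u,w)$. This vertex is heavy, because $v$ is. In $\Sigma_1$, it receives at most $2d(x)$ terms, each at most $d(x)^3$. In $\Sigma_2$, it receives at most $d(x)^2$ terms for each of its three possible positions on the walk, and each term is at most $d(x)^2$. Hence $\Sigma_1\le2\Phi_\sigma$ and $\Sigma_2\le3\Phi_\sigma$, which gives
\begin{equation}\label{eq:charge}
\E[Z_\ell]\le144\,\eps^2\ell^22^{-\ell/4}\E[\Phi_{t-17\ell}].
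\end{equation}

\emph{The recurrence.} Let $\gamma=1-\eps/8$. We claim that $\E[\Phi_t]\le n^5\gamma^{t-1}$ for all integers $t\le T+1$. This is trivial for $t\le1$. By~\eqref{eq:gain}, \eqref{eq:charge}, and induction,
\[
\E[\Phi_{t+1}]\le n^5\gamma^{t-1}\Bigl(1-\frac\eps4+144\,\eps^2\sum_{\ell\ge1}\ell^22^{-\ell/4}\gamma^{-17\ell}\Bigr).
\]
For small $\eps$, we have $\gamma^{-17}\le2^{1/8}$, so the series is bounded by an absolute constant. The last term is then at most $\eps/8$ if $\eps$ is small enough, and the claim follows. Since $\Phi_{T+1}$ is a nonnegative integer, a heavy vertex remains with probability at most $n^5\gamma^T$.
\end{proof}

\paragraph{Limited independence.} The proof only needs different rounds to be independent and, within a round, the events $v\in S_{(i,t)}$ to be $3$-wise independent over the pairs $(v,i)$. One random quadratic polynomial per round provides this. We take it over a field of characteristic two and suitable polynomial size, and we put $v$ in $S_{(i,t)}$ if the first $i+\log(1/\eps)$ bits of the value of the $t$-th polynomial at $(v,i)$ are zero. This uses $O(\log^2n)$ random bits in total.

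\section{Algorithm for the EREW PRAM}\label{sec:erew}

\subsection{Review of Luby's Algorithm}

Evaluating the process directly takes logarithmic time, but it needs more processors than we want to use. We therefore apply it only to graphs that are smaller than the input by a polylogarithmic factor. Luby's algorithm helps to produce them.

In one round of that algorithm, every vertex draws a number from $\{1,\dots,n^4\}$, and it wins if its number is smaller than those of all its neighbors. All edges that touch a neighbor of a winner are then deleted.

\begin{fact}[Luby~\cite{Lub86}]\label{fact:luby}
There is a constant $\theta<1$ such that in every graph, one round leaves at most a $\theta$ fraction of the edges in expectation.
\end{fact}

We use the standard EREW routines for prefix sums and for broadcasting within segments~\cite{JaJ92}. On an array of $N$ cells, they take $O(N/p+\log N)$ time with $p$ processors. If the array consists of slots of $z$ cells that are processed separately, they take $O(N/p+\log z)$ time. These routines let us extract an induced subgraph, or find the neighbors of a given set, in $O(\log n)$ time and linear work.

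A round of Luby's algorithm is fast when degrees are polylogarithmic. To keep the total work linear, we must also rebalance the remaining edges without a global prefix sum.

\begin{lemma}\label{lem:luby}
Suppose that $G$ has maximum degree at most $D=O(\log^7n)$. In $O(\log n)$ time and $O(m+n)$ work, an EREW PRAM can find, with high probability, an independent set $I$ such that the vertices with no neighbor in $I$ induce $O((m+n)/\log^5n)$ edges.
\end{lemma}

\begin{proof}
We run $r_0=O(\log\log n)$ rounds of Luby's algorithm, where $\theta^{r_0}\le\log^{-5}n$, and let $I$ be the set of winners. Let $m_r$ be the number of edges after $r\le r_0$ rounds. The random numbers of one vertex influence at most $D^{O(r_0)}=n^{o(1)}$ edges. By Fact~\ref{fact:luby} and McDiarmid's inequality~\cite{McD89}, with high probability $m_r\le\theta^rm+n^{2/3}$ for all $r\le r_0$. This gives the required number of edges.

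To implement the rounds, arrange the vertices in $k=\lceil\log^{15}n\rceil$ rows of length $g=\lceil n/k\rceil$, padding with isolated vertices. Shift each row cyclically by an independent uniform offset, and call each column a \emph{group}. Fix the random numbers of Luby's algorithm. After $r$ rounds, the number of darts in a group is a sum of $k$ independent terms in $[0,D]$, and its mean is $2m_r/g$. By the Chernoff and union bounds, with high probability it is at most
\[
z_r=\bigl\lceil4(\theta^rm+n^{2/3})/g+CD\log n\bigr\rceil
\]
for all groups and all $r$, where $C$ is a large enough constant. We report failure if a group exceeds this bound.

After $r$ rounds, we keep the darts of each group in a slot of $z_r$ cells, with the darts of each vertex still contiguous. The initial layout takes $O(\log n)$ time and linear work. A round consists of a constant number of operations within segments and of exchanges between the two darts of an edge. Each group then packs its surviving darts into its next slot, and each dart tells its partner its new address.

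Since $m\le nD$, the slot size $z_r$ is polylogarithmic, and $gz_r=O(\theta^rm+n/\log^7n)$. With $p=\lceil(m+n)/\log n\rceil$ processors, the total time is $\sum_{r\le r_0}O(gz_r/p+\log\log n)=O(\log n)$.
\end{proof}

\subsection{The EREW Algorithm}

We first evaluate the process. The clock of a set will be, up to scaling, the time at which it becomes available. Only sampled vertices take part in the computation.

\begin{lemma}\label{lem:schedule}
Let $G'$ be the subgraph induced by the union of all samples, and let $N\ge1$ bound its total number of vertices and edges. Given $G'$ and the samples, an EREW PRAM with $O(N\log^4n)$ processors can compute all winners in $O(\log n)$ time.
\end{lemma}

\begin{proof}
Consider the triples $(\alpha,\beta,\ell)$ with $\ell\le2\Lambda$ and $\beta\in P(\alpha,\ell)$. There are $O(\log^2n)$ types, and $\sum_\ell2\ell^2=O(\log^2n)$, so there are $O(\log^4n)$ triples. Each triple receives two private copies of the arrays of $G'$, one for each side of $H^\ell_{\alpha,\beta}$, and one processor per cell. It stores $H^\ell_{\alpha,\beta}$ with the darts of every vertex packed at the front of that vertex's segment. In an initial phase of $O(\log n)$ steps, we assign the processors, tell each its position in its segment, distribute the samples, and build the graphs of scale $2\Lambda$.

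For $\ell\le\Lambda$, the \emph{task} $(\alpha,\ell)$ computes $R_\alpha^\ell$ and the graphs $H^\ell_{\alpha,\beta}$. It is the only reader of the graphs $H^{2\ell}_{\alpha,\beta}$. Suppose that each of its triples also holds a private copy of the sets that it uses. By part 3 of Lemma~\ref{lem:structure}, only the first $16^\ell$ cells of a segment can be occupied, so a broadcast or prefix sum over them takes $O(\ell)$ steps.

A constant number of these operations, and of exchanges between paired darts, evaluates rules (a)--(d), for all $\beta$ in parallel. For each vertex, the at most $2\ell^2$ verdicts are combined and sent back along a binary tree. Each triple then deletes the darts that do not belong to $H^\ell_{\alpha,\beta}$, packs the others, and updates their pointers. Altogether, this takes $O(\ell)$ steps.

It remains to supply the private copies. For each scale $\ell$, a given set is used by $O(\ell^2)$ triples of that scale. As soon as the set is computed, each of its membership bits is passed down a fixed binary tree. The tree consists of a path with one node per scale, in increasing order, and a balanced tree hanging from each node whose leaves are the readers of that scale. A reader of scale $\ell$ thus receives its copy after $O(\ell)$ steps. These trees have $O(N\log^4n)$ nodes in total, and we give each node a processor.

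Hence there is a constant $K$ such that task $(\alpha,\ell)$ can finish within $K\ell$ steps after all its inputs have been computed. Counting from the end of the initial phase, we run it between steps
\[
K\bigl(\tau(\alpha,\ell)-\ell+2\Lambda\bigr)\qquad\text{and}\qquad K\bigl(\tau(\alpha,\ell)+2\Lambda\bigr).
\]
The starting time is nonnegative. By part 1 of Lemma~\ref{lem:structure}, every input either comes from the initial phase or is computed by a task that has ended by then. All tasks end by step $18K\Lambda=O(\log n)$.
\end{proof}

We can now prove the upper bound.

\begin{theorem}\label{thm:upper}
There is a randomized EREW PRAM algorithm that uses $\lceil(m+n)/\log n\rceil$ processors, runs in $O(\log n)$ time, and finds a maximal independent set with high probability.
\end{theorem}

\begin{proof}
The algorithm has three stages. Each stage finds an independent set and passes on the subgraph induced by the vertices that have no neighbor in it. All parameters refer to the original $n$. If an intermediate graph exceeds the bounds below, the algorithm reports failure.

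In the first stage, we run the process with $2^h=\Theta(\log^7n)$. A vertex belongs to some sample with probability $q\le2\eps T2^{-h}=O(\log^{-6}n)$. To draw the samples in linear work, each vertex first decides, by one comparison, whether it belongs to any of them. A vertex that does is given polylogarithmically many processors. It draws, from the conditional distribution, the first type in a fixed order whose sample contains it, and then it draws its later memberships independently. Rounding the probabilities to $O(\log n)$ bits changes the distribution by an inverse polynomial amount.

With high probability, $O(n/\log^6n)$ vertices are sampled. To count the edges between them, assign every edge to an endpoint of smaller degree, breaking ties arbitrarily. A vertex is assigned at most $\sqrt{2m}$ edges. By the Chernoff bound, with high probability the sampled vertices are assigned at most $2qm+O(\sqrt m\log n)$ edges in total. So Lemma~\ref{lem:schedule} applies with $N=O((m+n)/\log^6n)$. By Lemma~\ref{lem:progress}, the remaining graph has maximum degree $O(\log^7n)$ with high probability.

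In the second stage, we apply Lemma~\ref{lem:luby}. This leaves $O((m+n)/\log^5n)$ edges, and at most twice as many non-isolated vertices.

In the third stage, we run the process with $h=0$ on the non-isolated vertices. Lemma~\ref{lem:schedule} requires $O((m+n)/\log n)$ processors. By Lemma~\ref{lem:progress}, with high probability no edges remain.

The union $I$ of the three independent sets is independent. We output the vertices that have no neighbor in $I$. They induce no edges and include $I$, and every other vertex has a neighbor in $I$. Hence they form a maximal independent set.
\end{proof}

For the lower bound, we use the following theorem of Cook, Dwork, and Reischuk~\cite{CDR86}. If a Boolean function of $k$ bits has an input at which flipping any single bit changes the value, then every deterministic CREW PRAM that computes it takes $\Omega(\log k)$ steps.

\begin{theorem}\label{thm:lower}
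Every randomized CREW PRAM algorithm that finds a maximal independent set with probability at least $1-n^{-3}$ takes $\Omega(\log n)$ steps in the worst case.
\end{theorem}

\begin{proof}
Let $G_0$ consist of $k=\Theta(\sqrt n)$ disjoint cliques on $k+1$ vertices each, padded with isolated vertices. Let $v$ belong to clique $a$ and $v'$ to clique $b\ne a$. Let $u$ be the $b$-th vertex other than $v$ in clique $a$, and let $u'$ be the $a$-th vertex other than $v'$ in clique $b$. The \emph{switch} at $\{v,v'\}$ replaces the edges $vu$ and $v'u'$ by $vv'$ and $uu'$. It changes only four darts of the input.

There are fewer than $n^2$ switches. We can therefore fix the random bits so that the algorithm is correct on $G_0$ and on every graph obtained from it by one switch. On $G_0$, it outputs one vertex $v_a$ from each clique $a$. After the switch at $\{v_a,v_b\}$, it must omit $v_a$ or $v_b$. So for some $a$, there are at least $(k-1)/2$ values of $b$ for which this switch makes the algorithm omit $v_a$.

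These switches involve different edges, so any subset of them can be applied, in a constant number of steps. Whether $v_a$ is output is a Boolean function of this subset, and every single bit is sensitive at the empty subset. The algorithm therefore takes $\Omega(\log k)$ steps.
\end{proof}

Together, the two theorems give our first result.

\begin{corollary}[Restatement of Theorem~\ref{thm:time}]
A randomized EREW PRAM can find a maximal independent set with high probability in $O(\log n)$ time and $O(m+n)$ work. Every CREW PRAM algorithm that fails with probability at most $n^{-3}$ needs $\Omega(\log n)$ time, for any number of processors.
\end{corollary}

\subsection{Extensions}\label{sec:ext}

Standard reductions carry the time bound over to other problems. The graphs that they construct can be larger than the input, so we claim only polynomial work for them.

\begin{description}
\item[Maximal matching and vertex cover:] A maximal matching is a maximal independent set of the line graph. It can thus be found with high probability in $O(\log n)$ EREW time. It is a $2$-approximate maximum matching, and its endpoints form a $2$-approximate minimum vertex cover.

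\item[List coloring:] Suppose that every vertex $v$ has a list of $\deg(v)+1$ colors. Following Luby~\cite{Lub86}, create a node for each pair of a vertex and a color from its list. Join two nodes if they have the same vertex, or if they have adjacent vertices and the same color. A maximal independent set of this graph is a proper coloring from the lists, so the same time bound holds.
\end{description}

Both reductions can be computed in logarithmic space. The results of the next section therefore apply to these problems as well.

\section{Maximal Independent Set in Logarithmic Space}\label{sec:space}

We now evaluate the process recursively. A stage of scale $\ell$ will occupy $O(\ell)$ bits of the stack, and the clock will bound the height of the stack.

\begin{theorem}\label{thm:seed}
There is a deterministic $O(\log n)$-space algorithm that takes a graph and a seed of $O(\log^2n)$ bits as read-only inputs, and either outputs a maximal independent set or reports failure. For every graph, it succeeds with high probability over a uniformly random seed.
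\end{theorem}

\begin{proof}
We run the process with $h=0$. The seed consists of the polynomials described at the end of Section~\ref{sec:process}, so membership in a sample can be decided in $O(\log n)$ space.

The algorithm keeps one vertex in a global register, called the \emph{pebble}. In each graph $H^\ell_{\alpha,\beta}$, we number the neighbors of a vertex in the order of their names. We implement three procedures for each pair $(\alpha,\ell)$. The last two also take $\beta\in P(\alpha,\ell)$ and a side of $H^\ell_{\alpha,\beta}$ as arguments.
\begin{itemize}
\item $\Test$ reports whether the pebbled vertex belongs to $R_\alpha^\ell$.
\item $\Degree$ reports its degree in $H^\ell_{\alpha,\beta}$, or zero if it is not on the given side.
\item $\Move$ takes a number $k$ and moves the pebble to the $k$-th neighbor in $H^\ell_{\alpha,\beta}$. It returns the number that the old vertex has among the neighbors of the new one.
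\end{itemize}
The first two procedures leave the pebble where they found it. For $\ell>\Lambda$, the procedures read the graph and the seed directly, use $O(\log n)$ bits, and make no calls.

Let $\ell\le\Lambda$. Using the procedures of $(\alpha,2\ell)$, we can visit the neighbors of the pebbled vertex in $H^{2\ell}_{\alpha,\beta}$ one at a time. We move to a neighbor, store the returned number, make further calls there, and use the stored number to move back. By part 3 of Lemma~\ref{lem:structure}, these numbers are at most $16^\ell$.

The procedure $\Test$ first checks membership in $A=R_\alpha^{2\ell}$. It then goes through all $\beta\in P(\alpha,\ell)$ and visits each neighbor $w$ in $H^{2\ell}_{\alpha,\beta}$. There it tests whether $w\in R_\beta^{16\ell}$ and asks for the degree of $w$, which is its number of neighbors in $A$. If rule (d) is in force for $\beta$, it also tests whether $w\in W_\beta$. This decides all four rules.

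The procedure $\Degree$ checks that the pebbled vertex lies on the given side of $H^\ell_{\alpha,\beta}$. It then counts the neighbors in $H^{2\ell}_{\alpha,\beta}$ that lie on the other side of $H^\ell_{\alpha,\beta}$. The procedure $\Move$ finds the $k$-th such neighbor, moves there, and converts the returned number by a similar count. Both procedures check the sides by calling $\Test$ for $(\alpha,\ell)$ and for $(\beta,16\ell)$.

Each call stores a constant number of values that are at most $16^\ell$, the scale $\ell$, and the difference $\beta-\alpha$, whose coordinates are less than $\ell$ in absolute value. The current type itself is kept in another global register. A caller adds the stored difference to this register before calling a procedure of type $\beta$, and subtracts it afterwards. With a self-delimiting encoding, a stack frame of scale $\ell$ thus takes $O(\ell)$ bits.

By part 1 of Lemma~\ref{lem:structure}, a call from $(\alpha,\ell)$ lowers the clock by at least $\ell$. The only exception is a call from $\Degree$ or $\Move$ to $\Test$ for the same pair. Hence each pair has at most two frames on the stack. The pairs of scale at most $\Lambda$ have clocks in $[-\Lambda,16\Lambda]$, so their scales sum to at most $18\Lambda$. At most one further frame has a larger scale. The whole stack therefore takes $O(\Lambda)=O(\log n)$ bits.

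To decide whether $v\in U_{T+1}$, we place the pebble on each neighbor of $v$ in $G$ and call $\Test$ for $(\alpha,1)$, for every type $\alpha$. We first check that no edge has both endpoints in $U_{T+1}$. If the check passes, we output $U_{T+1}$, and otherwise we report failure. By Lemma~\ref{lem:progress}, the check passes with high probability.
\end{proof}

Adleman's argument~\cite{Adl78} turns the seed into advice. If we draw $n^2$ independent seeds, they all fail on a given graph with probability less than $2^{-n^2}$. By the union bound, some list of $n^2$ seeds contains a successful seed for every graph on $n$ vertices. Trying the seeds of this list in turn takes only $O(\log n)$ additional bits.

\begin{corollary}[Restatement of Theorem~\ref{thm:space}]
Given read-only access to $O(\log^2 n)$ random bits, one can find a maximal independent set with high probability in $O(\log n)$ space. Moreover, one can find a maximal independent set deterministically in $O(\log n)$ space, given a polynomial-length advice string that depends only on $n$.
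\end{corollary}

Finally, suppose that for some $\delta>0$, a language in $\mathsf{DSPACE}(O(k))$ requires circuits of size $2^{\delta k}$ at all sufficiently large input lengths $k$. Klivans and van Melkebeek~\cite{KvM02} show that there is then a pseudorandom generator with seed length $O(\log N)$, computable in $O(\log N)$ space, that fools circuits of size $N$ with small constant error. For a fixed graph, the success of a seed in Theorem~\ref{thm:seed} is decided by a circuit of polynomial size. So some output of the generator is successful, and we can try all outputs, recomputing their bits when needed. Under this assumption, a maximal independent set can be found in uniform deterministic logarithmic space.

\begin{thebibliography}{AAB{+}11}
\small

\bibitem[AAB{+}11]{AAB11} Y.~Afek, N.~Alon, O.~Barad, E.~Hornstein, N.~Barkai, and Z.~Bar-Joseph. A biological solution to a fundamental distributed computing problem. \emph{Science}, 331(6014), 2011.

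\bibitem[ABI86]{ABI86} N.~Alon, L.~Babai, and A.~Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms}, 7(4), 1986.

\bibitem[Adl78]{Adl78} L.~Adleman. Two theorems on random polynomial time. In \emph{FOCS}, 1978.

\bibitem[BFS12]{BFS12} G.~E. Blelloch, J.~T. Fineman, and J.~Shun. Greedy sequential maximal independent set and matching are parallel on average. In \emph{SPAA}, 2012.

\bibitem[BRS21]{BRS21} A.~Biswas, V.~Raman, and S.~Saurabh. Approximation in (poly-) logarithmic space. \emph{Algorithmica}, 83, 2021. arXiv:2008.04416.

\bibitem[CDR86]{CDR86} S.~Cook, C.~Dwork, and R.~Reischuk. Upper and lower time bounds for parallel random access machines without simultaneous writes. \emph{SIAM J. Comput.}, 15(1), 1986.

\bibitem[CHL01]{CHL01} K.~W. Chong, Y.~Han, and T.~W. Lam. Concurrent threads and optimal parallel minimum spanning trees algorithm. \emph{J. ACM}, 48(2), 2001.

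\bibitem[CL95]{CL95} K.~W. Chong and T.~W. Lam. Finding connected components in $O(\log n\log\log n)$ time on the EREW PRAM. \emph{J. Algorithms}, 18(3), 1995.

\bibitem[FN18]{FN18} M.~Fischer and A.~Noever. Tight analysis of parallel randomized greedy MIS. In \emph{SODA}, 2018.

\bibitem[GG25]{GG25} M.~Ghaffari and C.~Grunau. Towards true work-efficiency in parallel derandomization: MIS, maximal matching, and hitting set. arXiv:2504.15700, 2025.

\bibitem[Gha22]{Gha22} M.~Ghaffari. Local computation of maximal independent set. In \emph{FOCS}, 2022.

\bibitem[GJ26]{GJ26} M.~Ghaffari and C.~Jiang. True work-efficiency in parallel derandomization. arXiv:2608.21987, 2026.

\bibitem[GU19]{GU19} M.~Ghaffari and J.~Uitto. Sparsifying distributed algorithms with ramifications in massively parallel computation and centralized local computation. In \emph{SODA}, 2019.

\bibitem[HZ96]{HZ96} S.~Halperin and U.~Zwick. An optimal randomised logarithmic time connectivity algorithm for the EREW PRAM. \emph{J. Comput. Syst. Sci.}, 53(3), 1996.

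\bibitem[J\'aJ92]{JaJ92} J.~J\'aJ\'a. \emph{An Introduction to Parallel Algorithms}. Addison-Wesley, 1992.

\bibitem[JM95]{JM95} D.~B. Johnson and P.~Metaxas. A parallel algorithm for computing minimum spanning trees. \emph{J. Algorithms}, 19(3), 1995.

\bibitem[KS26]{KS26} S.~Khoury and A.~Schild. No truly sublogarithmic-round algorithm for distributed MIS in the LOCAL model. arXiv:2610.18215, 2026.

\bibitem[KvM02]{KvM02} A.~R. Klivans and D.~van Melkebeek. Graph nonisomorphism has subexponential size proofs unless the polynomial-time hierarchy collapses. \emph{SIAM J. Comput.}, 31(5), 2002.

\bibitem[KW85]{KW85} R.~M. Karp and A.~Wigderson. A fast parallel algorithm for the maximal independent set problem. \emph{J. ACM}, 32(4), 1985.

\bibitem[Lub86]{Lub86} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.}, 15(4), 1986.

\bibitem[McD89]{McD89} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, 1989.

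\bibitem[Ona18]{Ona18} K.~Onak. Round compression for parallel graph algorithms in strongly sublinear space. arXiv:1807.08745, 2018.

\bibitem[Ope26]{Ope26} OpenAI. Exact derandomization of logarithmic space: $\mathsf{L}=\mathsf{RL}=\mathsf{BPL}$. Preprint, github.com/openai/math, 2026.

\bibitem[Rei08]{Rei08} O.~Reingold. Undirected connectivity in log-space. \emph{J. ACM}, 55(4), 2008.

\end{thebibliography}

\end{document}
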